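\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\sB}{\mathsf B}\newcommand{\fM}{\mathfrak M}\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}

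\begin{document}
\title{Logarithmic moduli spaces of stable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct logarithmic moduli spaces of slope stable sheaves for an arbitrary projective simple normal crossings degeneration, in every rank and dimension. Their boundary points are algebraically transverse torsion-free sheaves on expansions of the special fiber. When rank and degree are coprime, they are proper Deligne--Mumford stacks extending the usual moduli spaces of the smooth fibers. For surfaces and Calabi--Yau threefolds they carry virtual classes, so the higher rank Donaldson and Donaldson--Thomas invariants of a smooth fiber are integrals over moduli of sheaves on expansions.

There are two main ingredients. The first is a stability condition, which imposes Gieseker's condition for nodal curves along a foliation of the dual complex by segments. The second is a boundedness theorem. The Chern classes of a semistable sheaf determine convex piecewise linear functions, and their Legendre transforms produce a canonical expansion, of bounded complexity, on which the sheaf is defined.
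\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Context}
Suppose a smooth projective variety degenerates to a simple normal crossings (snc) variety $X_0$. Simpson's construction~\cite{Sim} provides a limit for its moduli space of stable sheaves. However, the limiting sheaves need not be perfect complexes, and the obstruction theory is lost. For curves, Gieseker repaired this by using vector bundles on expansions of $X_0$, see~\cite{Gie,NS,Kau}. For two surfaces glued along a curve, Donaldson asked for a theory of stable sheaves whose invariants agree with those of a smoothing~\cite{Don}, and Li proposed building it on expanded degenerations~\cite{Li}.

For \emph{quotient} sheaves there is now a general answer. Li and Wu treated degenerations with smooth double locus~\cite{LW}. Maulik and Ranganathan treated points and curves in snc geometries~\cite{MR}. Kennedy-Hunt constructed the logarithmic Quot space~\cite{KH}, and Kennedy-Hunt and Ranganathan proved that it is proper~\cite{KHR}. The last paper identifies a logarithmic moduli space of stable sheaves as the goal of this program. More recently, Dell, Hu, Kennedy-Hunt, Manali Rahul and Schimpf constructed an abelian category of logarithmic coherent sheaves, and pointed to higher rank logarithmic Donaldson--Thomas theory as a missing piece~\cite{DHKMS}.

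In this paper we construct such a moduli space for slope stability.

\subsection{Main results}
Let $X\to C$ be a flat projective morphism from a smooth complex variety to a smooth curve, with connected fibers of dimension $n\geq 2$. We assume that it is smooth away from $0\in C$ and that
\[
X_0=Y_1\cup\dots\cup Y_{k+1}
\]
is a reduced snc divisor, with $k\geq 1$. Fix a relatively ample line bundle $H$, an ordering of the components, and rational numbers $\theta_1,\dots,\theta_{k+1}$ with sum zero.

By a \emph{logarithmic sheaf} we mean an algebraically transverse sheaf on an expansion of $X_0$ that is torsion-free on every stratum. Two such sheaves are \emph{equivalent} if they agree on a common further expansion. The \emph{class} $\bv$ of a sheaf $F$ consists of its rank $r>0$, its Hilbert polynomial, and the numbers $\int\ch_l(F)H^{n-l}$.

The ordering of the components singles out certain chains of rational curves in every expansion. We call $F$ \emph{(semi)stable} if it satisfies Gieseker's condition on the generic such chains, and its direct image on $X_0$ is slope (semi)stable with respect to $H$ and $\theta$. See Definition~\ref{def:stable}. For curves this is Gieseker's definition, up to the twist by $\theta$. The condition on chains holds automatically for ideal sheaves of transverse subschemes of codimension at least two, which are the objects of~\cite{LW,MR}.

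\begin{mainthm}[Properness]\label{thm:A}
For each class $\bv$ there is a smooth algebraic stack $\cT_C\to C$, which is an isomorphism over $C\setminus 0$, a flat projective family of expansions $\mathcal X\to\cT_C$, and an \emph{open} substack $\fM$ of the stack of coherent sheaves on the fibers of $\mathcal X$, with the following properties.
\begin{enumerate}[(i)]
\item Over $C\setminus 0$, the points of $\fM$ are the slope semistable torsion-free sheaves of class $\bv$. Over $0$ they are semistable logarithmic sheaves of class $\bv$, and every such sheaf is equivalent to one of them.
\item The morphism $\fM\to C$ is of finite type and satisfies the existence part of the valuative criterion.
\item The stable locus of $\fM$ is a $\Gm$-gerbe over a Deligne--Mumford stack $\cM$ that is separated over $C$.
\end{enumerate}
In particular, $\cM\to C$ is proper if there are no strictly semistable objects. This holds if $r$ and $c_1\cdot H^{n-1}$ are coprime and $\theta$ is general.
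\end{mainthm}

Openness is essential: it says that the deformation theory of $\fM$ over $\cT_C$ is that of a single perfect complex on a Gorenstein variety.

The hardest part of Theorem~\ref{thm:A} is boundedness. Our sheaves are not presented as quotients of a fixed sheaf, so the results of~\cite{KHR} do not apply to them directly, and we do not use those results. Expansions correspond to subdivisions of a simplex $\Delta$ whose vertices are the $Y_i$.

\begin{mainthm}[Canonical expansions]\label{thm:B}
For each class $\bv$ there are finitely many integral linear forms $w_1,\dots,w_N$ such that every semistable logarithmic sheaf $F$ of class $\bv$ is equivalent to one on the expansion obtained by cutting $\Delta$ along hyperplanes
\[
w_1=a_1(F),\quad\dots,\quad w_N=a_N(F).
\]
The rational numbers $a_i(F)$ are computed from Chern numbers of $F$. In families they are continuous piecewise linear functions.
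\end{mainthm}

The stack $\cT_C$ is the toric stack associated to a subdivision of the space of constants $(a_i)$. Its fiber over $0$ is a divisor $\sum_\rho m_\rho\cT_\rho$, indexed by the vertices $\rho$ of the subdivision.

Let $L$ be a line bundle on $X$. For a sufficiently fine subdivision there is a closed substack $\cM_L\subset\cM$ on which the determinant equals $L$, up to twisting by a piecewise linear function. Let $\cM_{L,\rho}$ be its restriction to $\cT_\rho$.

\begin{mainthm}[Virtual classes]\label{thm:C}
Assume that there are no strictly semistable objects. Assume that $n=2$, or that $n=3$ and every fiber has an anticanonical section that is nonzero on each irreducible component. Then $\cM_L\to\cT_C$ has a perfect obstruction theory. For $b\neq0$ it induces the usual virtual class on the moduli space $M_L(X_b)$ of stable sheaves with determinant $L$. For every operational Chow class $\eta$ on $\cM_L$,
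\[
\int_{[M_L(X_b)]^{\mathrm{vir}}}\eta\;=\;\sum_\rho m_\rho\int_{[\cM_{L,\rho}]^{\mathrm{vir}}}\eta .
\]
\end{mainthm}

The left side includes algebraic Donaldson invariants~\cite{Moc}, virtual Euler characteristics, and Donaldson--Thomas invariants of Calabi--Yau threefolds~\cite{Tho}, in any rank. The formula is an analogue for sheaves of the decomposition theorem of~\cite{ACGS}.

The closest earlier results in higher rank concern surfaces with smooth double locus. Gieseker and Li studied semistable sheaves on expansions of such surfaces~\cite{GL}; see~\cite[Section~1]{Kuhn} for an account of Li's subsequent work. Kuhn constructed proper moduli spaces, virtual classes and a gluing formula for surfaces fibered over nodal curves~\cite{Kuhn}. Sheshmani considers expanded degenerations for two-dimensional sheaves on threefolds, under hypotheses on the stable locus~\cite{She}. Related theories include the logarithmic Picard group~\cite{MW} and moduli of parabolic sheaves~\cite{Tal}. The paper~\cite{DHKMS} also refers to work of Kennedy-Hunt, Poiret and Song on moduli of logarithmic sheaves, which was not available to us.

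\subsection{Overview}

\subsubsection{Choosing a limit}
To extend a sheaf from the generic fiber to an expansion, one must choose a lattice in it at each point of $\Delta$. Langton's theorem chooses the lattices at the vertices, and the problem is to interpolate between them. One could take the lattices generated by the sections of Langton's limit. This rule has no evident open characterization, because a globally generated sheaf on a toric surface can have higher cohomology.

We instead foliate each face of $\Delta$ by parallel segments, whose ends lie in smaller faces, and interpolate along one segment at a time. Each segment is a problem about a nodal curve over a larger field. There the higher cohomology vanishes, and Gieseker's condition selects a unique answer.

\subsubsection{Convexity}
Suppose the expansion has been partly determined. We show that the next Chern character of the sheaf has a definite sign on the components not yet accounted for. This sign makes a certain intersection number a convex function of the positions of test hyperplanes. Its gradient lies in a fixed box, so its Legendre transform supplies boundedly many new hyperplanes. We do this with $\ch_1$ and $\ch_2$ for one coordinate of $\Delta$ at a time, and then with the remaining Chern characters.

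Bounding a tropical cycle by projecting it to hypersurfaces is an idea of Nishinou and Siebert~\cite{NiS}. It is combined with an induction on dimension in~\cite{KHR}, which is the model for our last step. The convex function is a mixed Monge--Amp\`ere energy, as in~\cite{BFJ}.

\subsection{Future directions}
We treat degenerations and slope stability. We do not treat pairs, Gieseker or Bridgeland stability, or good moduli spaces in the strictly semistable case. Theorem~\ref{thm:C} is also not a gluing formula. Expressing each term through sheaves on the individual components, which is the second half of Donaldson's question, remains open in this generality.

\subsection{Roadmap}
Section~\ref{sec:prelim} collects background on expansions and three tools. Section~\ref{sec:stab} defines stability, and Section~\ref{sec:limits} proves the existence and uniqueness of limits. Section~\ref{sec:convex} contains the convexity argument, which is used in Section~\ref{sec:bounded} to prove Theorem~\ref{thm:B}. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Section~\ref{sec:assemble}.

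\subsection{Conventions and terminology}
Individual sheaves may be defined over any algebraically closed extension of $\CC$, and all bounds are independent of this field. We write $t$ for a local coordinate at $0\in C$. Points of polyhedra are rational unless stated otherwise. The cell \emph{of} a point is the cell containing it in its relative interior.

\section{Preliminaries}\label{sec:prelim}

\subsection{Expansions}
For $0\leq j\leq k$ let
\[
\Delta_j=\{u\in\RR^j: u_i\geq0,\ u_1+\dots+u_j\leq 1\},\qquad \Delta=\Delta_k,
\]
and let $q_j\colon\Delta\to\Delta_j$ be the projection. On $\Delta$ put $u_{k+1}=1-u_1-\dots-u_k$. The \emph{indices} of a point of $\Delta$, or of its face, are the $i\leq k+1$ with $u_i>0$.

The divisors $Y_i$ define a smooth map $X\to[\mathbb A^{k+1}/\Gm^{k+1}]$. A rational polyhedral subdivision $\Gamma$ of $\Delta$ therefore gives, after ramified base change, a toroidal modification of $X$ with reduced special fiber~\cite{KKMS}. This fiber $X_\Gamma$ is an \emph{expansion}. It has a smooth map to the stack $\sB_\Gamma$, which is the special fiber of the corresponding toric degeneration modulo its torus.

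A cell $\gamma$ gives a normal closed stratum $X_\gamma$ of dimension $n-\dim\gamma$, possibly empty or disconnected. Its interior $X_\gamma^\circ$ is a torus bundle over an open stratum of $X_0$. The scheme $X_\Gamma$ is Gorenstein, and its dualizing sheaf is the pullback of $K_{X/C}$. A refinement induces a proper map $\pi$ with $R\pi_*\cO=\cO$.

A function $\phi$ that is affine with integer slopes on each cell defines a line bundle $\cO(\phi)$, from the vertical divisor with coefficients $\phi(p)$ at the vertices $p$. Intersection of Cartier divisors is commutative~\cite[Theorem~2.4]{Ful}, so in $A_*(X_\Gamma)_\QQ$ we have
\begin{equation}\label{eq:sym}
\sum_p\phi(p)\,c_1(\cO(\psi))\cap[X_p]=\sum_p\psi(p)\,c_1(\cO(\phi))\cap[X_p].
\end{equation}
Taking $\psi$ constant gives $c_1(\cO(\phi))\cap[X_\Gamma]=0$.

\subsection{The tower of an arrangement}
An \emph{arrangement} $\Gamma$ is a finite list of hyperplanes $w=a$, with $w$ an integral linear form on $\RR^k$ and $a\in\QQ$. We use the same letter for the induced subdivision of $\Delta$. An arrangement has \emph{level $j$} if it involves only $u_1,\dots,u_j$, in which case it also subdivides $\Delta_j$. Write $\Gamma_j$ for the level $j$ part of $\Gamma$.

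We call $\Gamma$ \emph{cylindrical} if it contains the facets of each $\Delta_j$ and is closed under elimination. The latter means that for two nonparallel hyperplanes with the same last variable, it contains the hyperplane obtained by eliminating that variable. In this case $q_j$ maps cells of $\Gamma$ onto cells of $\Gamma_j$. Every arrangement has a cylindrical closure, whose constants are linear in the original ones. Cylindrical arrangements are thus cofinal among subdivisions.

A cylindrical $\Gamma$ gives a tower
\[
X_\Gamma=X^k\to X^{k-1}\to\dots\to X^0=X_0,\qquad X^j=X_{\Gamma_j},
\]
in which each map has fibers of dimension at most one. Write $\pi_j\colon X_\Gamma\to X^j$. Let $\sB^j$ be the stack attached to the subdivision $\Gamma_j$ of $\Delta_j$. The divisors $Y_1,\dots,Y_j$ and $Y_{j+1}+\dots+Y_{k+1}$ define a flat map $X^j\to\sB^j$ with reduced snc fibers. An open subset of $X^j$ is \emph{big} if its complement has codimension at least two in every fiber.

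Let $\Delta^{(j)}\subset\Delta$ be the union of the faces with at most one index greater than $j$. The strata of $X^j$ corresponding to cells in $\Delta^{(j)}$ form the smooth locus of $X^j\to\sB^j$, and $\pi_j$ is an isomorphism over this locus. We call a cell of $X^j$ with exactly two indices greater than $j$ a \emph{band}. The strata of the bands form the locus where the fibers are nodal.

\subsection{Families and traits}\label{sec:families}
A \emph{family of arrangements} consists of a finite smooth fan, an integral linear function $t$ that is positive on its support away from the origin, and a list of hyperplanes whose constants are linear functions on the fan. We identify a nonzero cone $\sigma$ with the polytope $\sigma\cap\{t=1\}$, so each $u\in\sigma$ gives an arrangement $\Gamma_u$. We require that $\Gamma_u$ be cylindrical, that its combinatorial type be constant on the interior of $\sigma$, and that its vertices be integral linear functions of $u\in\sigma$. The last two conditions can always be achieved by subdividing and passing to a finite index sublattice, and they persist under further subdivision.

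Let $\cT$ be the quotient of the toric variety of the fan by its torus, and put $\cT_C=\cT\times_{[\mathbb A^1/\Gm]}C$. This stack is smooth and agrees with $C$ away from $0$. The arrangements define a projective family $\mathcal X\to\cT_C$, which is flat with reduced fibers by~\cite[Sections~4 and~5]{AK}. Its fiber over the stratum of $\sigma$ is $X_{\Gamma_u}$ for any interior point $u$.

A \emph{trait} is a complete discrete valuation ring $R$ over $C$ whose closed point lies over $0$. We write $K$ for its fraction field and $\varpi$ for a uniformizer, and extend $R$ freely. We attach to it an ordered group $\Lambda$ and elements $t^\lambda$ for $\lambda\in\Lambda_{\geq0}$.
\begin{itemize}
\item If $t\neq0$ in $R$, then $\Lambda=\QQ$ and the $t^\lambda$ are compatible roots of $t$.
\item If $t=0$ in $R$, then $\Lambda=\QQ\oplus\QQ\epsilon$ with $\epsilon$ a positive infinitesimal. We put $t^{b\epsilon}=\varpi^b$, and $t^\lambda=0$ if $\lambda$ is not infinitesimal.
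\end{itemize}
A $\Lambda$-valued point $u$ of $\sigma$ gives the $R$-point $m\mapsto t^{\langle m,u\rangle}$ of $\cT_C$, and every $R$-point has this form. An arrangement $\Gamma$ with constants in $\Lambda$ thus defines flat $R$-schemes $X^j_R$, stacks $\sB^j_R$, and $X_{\Gamma,R}=X^k_R$.

In the first case the generic fiber of $X_{\Gamma,R}$ is $X_K$. In the second case it is the expansion obtained by setting $\epsilon=0$, while the closed fiber is obtained by taking $\epsilon$ small, positive and rational. We then have \emph{conservation of number}: a Chern number on a component $X_{\bar p}$ of the generic fiber is the sum of the same numbers on the components $X_p$ with $p\equiv\bar p\bmod\epsilon$.

\subsection{Logarithmic sheaves}

\begin{definition}
A \emph{logarithmic sheaf} on $X_\Gamma$ is a coherent sheaf $F$ that is flat over $\sB_\Gamma$ and whose restriction to each $X_\gamma^\circ$ is torsion-free. More generally, a sheaf on an open subset of $X^j$ or $X^j_R$ is \emph{good} if it is flat over $\sB^j$ or $\sB^j_R$, with torsion-free fibers.
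\end{definition}

These conditions are open in flat families~\cite[11.3.10 and 12.1.1]{EGA}. They are preserved by pullback to a refinement, and $R\pi_*\pi^*F=F$. Since $X_\Gamma\to\sB_\Gamma$ is smooth, a logarithmic sheaf is a perfect complex. It is locally free at each point of codimension at most one in its open stratum. We use the same letter for a sheaf and its pullbacks.

We need one tool to coarsen an expansion and one to refine it. Both are variants of familiar statements; compare~\cite[Section~2]{KHR} and~\cite{Tev,KH}.

\begin{lemma}[Descent]\label{lem:descent}
Let $g\colon B'\to B$ be a projective surjective toric morphism with connected fibers of dimension at most one, or the special fiber of such a morphism of toric degenerations. Let $Y\to B$ be smooth, and let $F$ be a coherent sheaf on $Y\times_BB'$ that is flat over $B'$. Suppose that for each closed point $b$ and each $P\cong\PP^1$ in $g^{-1}(b)$, we have
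\[
Rg_*\big(F|_{Y_b\times P}\otimes\cO_P(-1)\big)=0.
\]
Then $Rg_*F$ is a sheaf, it is flat over $B$, and its pullback is $F$.
\end{lemma}

\begin{proof}
Let $Z$ be the reduced fiber over $b$, which is a point or a chain of rational curves. By the resolution of the diagonal of $\PP^1$, the sheaf $F$ is pulled back from $Y_b$ on each $Y_b\times P$, and hence on $Y_b\times Z$.

Since $Rg_*\cO=\cO$, the cone of $Lg^*\cO_b\to\cO_Z$ has zero direct image. The fibers have dimension at most one, so the same holds for each of its cohomology sheaves. A coherent sheaf supported on $Z$ with zero direct image is an iterated extension of the sheaves $\cO_P(-1)$, by the classification of simple perverse coherent sheaves~\cite[Section~3.5]{VdB}. Flatness, the hypothesis and the projection formula now give
\[
Rg_*F\otimes^L\cO_b=Rg_*(F|_{Y_b\times Z}).
\]
The right side is a sheaf for every $b$, so $Rg_*F$ is a flat sheaf. The map $g^*g_*F\to F$ is an isomorphism on all fibers over $B'$, so it is an isomorphism.
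\end{proof}

The lemma applies locally whenever a subdivision is cut by one more hyperplane.

\begin{lemma}[Flattening]\label{lem:flatten}
Let $Q$ be a coherent sheaf on an open subset of $X^j_R$, and let $m\geq0$. Suppose that $Q_K$ is flat over $\sB^j_K$ outside a closed set with fibers of dimension less than $m$. After refining $\Gamma_j$, the pullback of $Q$ modulo $R$-torsion has the same property over $\sB^j_R$.

In particular, if a closed subset of $X^j_K$ has fibers of dimension less than $m$, then after a refinement so does its closure.
\end{lemma}

\begin{proof}
Work on one of finitely many affine charts $[B/T]$ of $\sB^j_R$. By Raynaud and Gruson~\cite[Part~I, 5.2.2]{RG}, the strict transform has the required property on the blowup of $B$ in some ideal $I$ with $I_K=(1)$. Let $J$ be the sum of the $T$-translates of $I$. The nonzero weight spaces of $\cO(B)$ are free of rank one over $R$, so $J$ is generated by finitely many monomials $t^\lambda x^w$. Choose a refinement $B'\to B$ on which $J$ is invertible.

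Let $\xi$ be the generic point of a $T$-orbit in $B'$. Some translate of $I$ generates $J$ at $\xi$. Translation fixes both $\xi$ and $J$, so $I$ itself generates $J$ at $\xi$. Near $\xi$ the map $B'\to B$ therefore factors through the blowup. Where the pullback of the strict transform is flat, it equals the pullback of $Q$ modulo $R$-torsion. The property thus holds over $\xi$, and by equivariance over its orbit.

For the last statement, apply this to the structure sheaf of the closure, and use that fiber dimension is locally constant at generic points of fibers where the map is flat.
\end{proof}

\subsection{A boundedness toolbox}
Write the Hilbert polynomial of an $n$-dimensional sheaf as $\sum_i a_i\binom{m+n-i-1}{n-i}$. If the polarization is very ample, then $a_i$ is the Euler characteristic on a general $i$-dimensional linear section. Let $\mu_{\max}$ be the maximum of $a_1/a_0$ over nonzero subsheaves.

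\begin{theorem}[{Langer~\cite[Theorem~4.4]{La04}}]\label{thm:langer}
Consider a set of pure $n$-dimensional sheaves on a bounded family of polarized projective schemes, with $a_0$, $a_1$ and $\mu_{\max}$ bounded. The set is bounded if all $a_i$ are bounded below. It is also bounded if the sheaves are $S_2$ and $a_2$ is bounded below.
\end{theorem}

In particular, in such a set $a_n$ is bounded above once $a_2,\dots,a_{n-1}$ are bounded below.

\begin{lemma}\label{lem:tool}
Let $V$ be a reduced projective scheme of pure dimension $n$, with $\cO(1)$ very ample. Consider a set of torsion-free sheaves $G$ of rank $r$.
\begin{enumerate}[(i)]
\item Suppose that $a_1$ and $\mu_{\max}$ are bounded and $a_2$ is bounded below. Then there is an $m$ such that each $G(m)$ has sections, defined outside a closed set of codimension three, that generate it at all points of codimension at most one.
\item Suppose that $V$ is smooth, that $G^{\vee\vee}(m)$ is generically generated by global sections for a fixed $m$, and that the degrees of $\ch_1,\dots,\ch_{l-1}$ are bounded, where $2\leq l\leq n+1$. If $l\leq n$, then $\ch_l(G)N_1\cdots N_{n-l}$ is bounded above for any fixed globally generated line bundles $N_i$. If $l=n+1$, the set is bounded.
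\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation. If the top dimensional cycle of a sheaf has degree $e$, then cones over the cycle give forms of degree $e$ that cut out its support and annihilate the sheaf at the generic points of the cycle.

(i) By Theorem~\ref{thm:langer} the $S_2$-hulls $G'$ are bounded. Hence the codimension two cycle of $G'/G$ has bounded degree. Multiply generating sections of a twist of $G'$ by the forms above.

(ii) We first show that $\ch_i(G)$ takes finitely many values modulo numerical equivalence for $i<l$. After the twist, $c_1$ is effective of bounded degree, which settles $i=1$. Every torsion-free quotient of $G(m)$ also has effective $c_1$, so $\mu_{\max}$ is bounded.

Let $G^{(i)}\subset G^{\vee\vee}$ be the largest subsheaf that agrees with $G$ in codimension at most $i$. If $l>2$, then $G^{(1)}$ is bounded by Theorem~\ref{thm:langer}. Suppose $G^{(i-1)}$ is bounded, where $2\leq i<l$. The sheaf $Q=G^{(i-1)}/G^{(i)}$ is zero or pure of codimension $i$. Its cycle represents $\ch_i(G^{(i-1)})-\ch_i(G)$, so it has bounded degree. This proves the claim for $i$. If $i+1<l$, then $a_{i+1}(G^{(i)})\geq a_{i+1}(G)$ bounds the slope of $Q$ from above. By the observation, $Q$ is a quotient of a bounded sheaf of the same dimension. Grothendieck's lemma, that such pure quotients are bounded when their slopes are bounded above~\cite[Lemma~1.7.9]{HL}, now shows that $G^{(i)}$ is bounded. The claim follows by induction.

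The case $l=n+1$ now follows from Theorem~\ref{thm:langer}. Otherwise, restrict to a general complete intersection of the $N_i$. There $G$ is torsion-free, and $\mu_{\max}$ and $a_0,\dots,a_{l-1}$ are bounded for the reasons just given. Its Euler characteristic is thus bounded above, and Riemann--Roch gives the result.
\end{proof}

\section{Stable logarithmic sheaves}\label{sec:stab}

\subsection{Leaves and chains}
Consider a face of $\Delta$ whose two largest indices are $i<i'$. Foliate its interior by the segments on which all coordinates other than $u_i$ and $u_{i'}$ are constant. We call these segments \emph{leaves}. Every point of $\Delta$ other than a vertex lies in the interior of a unique leaf, and the ends of a leaf lie in smaller faces. The fibers of $q_j$ in a band of $X^j$ are leaves.

Given a leaf $\ell$, refine $\Gamma$ so that $\ell$ is an edge of some $X^j$, for instance with $j=i-1$. Its stratum $Z_\ell\subset X^j$ has codimension one. The fiber of $\pi_j$ over a generic point of $Z_\ell$ is a chain $P_\ell$ of rational curves with two end points, possibly reduced to a point. A logarithmic sheaf is locally free near $P_\ell$.

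A vector bundle on a chain satisfies \emph{Gieseker's condition} if it is globally generated and no nonzero section vanishes at both end points~\cite{Gie,NS}. It is then a sum of copies of $\cO$ and $\cO(1)$ on each component. The condition is unchanged by inserting components on which the bundle is trivial.

For an $n$-dimensional sheaf $E$ on $X_0$, of rank $r_i$ on $Y_i$, put
\[
\mu_\theta(E)=\frac{a_1(E)+\sum_i\theta_ir_i}{a_0(E)}.
\]
Since $\sum\theta_i=0$, this extends the usual slope on the smooth fibers and is constant in flat families.

\begin{definition}\label{def:stable}
A logarithmic sheaf $F$ is \emph{admissible} if it satisfies Gieseker's condition on every chain $P_\ell$. It is \emph{semistable} if, in addition, $\mu_\theta(E)\leq\mu_\theta(\pi_{0*}F)$ for all subsheaves $E\subset\pi_{0*}F$ with $0<a_0(E)<a_0(\pi_{0*}F)$. It is \emph{stable} if the inequality is always strict.
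\end{definition}

These notions depend only on the equivalence class of $F$.

Suppose that $r$ and $c_1H^{n-1}$ are coprime. A subsheaf with constant rank less than $r$ cannot give equality. For a subsheaf with nonconstant rank, equality puts $\theta$ on one of a locally finite set of hyperplanes. So for general $\theta$, semistable sheaves are stable.

Admissibility amounts to finitely many conditions. A band $\tau$ of $X^j$ is subdivided in $\Gamma$ by \emph{walls}, which are graphs of affine functions on $q_j(\tau)$. The reduced fiber of $\pi_j$ over a generic point of its stratum is a chain $P_\tau$, with one component for each wall.

\begin{lemma}\label{lem:band}
Let $\ell$ be a leaf through the interior of $\tau$. Then $F$ satisfies Gieseker's condition on $P_\ell$ if and only if it satisfies it on $P_\tau$ and is trivial on each component whose wall has nonintegral slope.
\end{lemma}

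\begin{proof}
Write a wall as $mu_i=w+a$, with $w$ an integral form on $q_j(\tau)$ and $m>0$ minimal. After a field extension, $P_\ell\to P_\tau$ is a cyclic cover of degree $m$ on the corresponding component. If $m>1$, the pullback of a bundle can be a sum of copies of $\cO$ and $\cO(1)$ only if the bundle is trivial.
\end{proof}

\subsection{Direct images}
The following is the standard local computation for Gieseker bundles.

\begin{lemma}\label{lem:node}
Let $g\colon Y'\to Y$ be a map of flat nodal families over a base, which inserts a chain $P$ over a generic point $z$ of the double locus of a fiber. Let $F$ be locally free near $P$ and globally generated on $P$. Near $z$, the sheaf $R^1g_*F$ vanishes, and $g_*F$ is flat over the base, commutes with base change, and generates $F$. Its fiber is torsion-free at $z$ if and only if $F|_P$ satisfies Gieseker's condition.
\end{lemma}

\begin{proof}
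The functor $R^1g_*$ is right exact and $H^1(P,F)=0$, so $R^1g_*F=0$. This gives flatness and base change. The sheaf $\mathfrak m_zF$ is a quotient of a sum of copies of $F$, so it has no $R^1g_*$, and sections on $P$ lift. In the fiber, the sections of $g_*F$ supported at $z$ are the sections on $P$ vanishing at both ends.
\end{proof}

\begin{corollary}\label{cor:images}
Let $F$ be admissible. Then $\pi_{j*}F$ is torsion-free. On a big open subset of $X^j$ it is good, its formation commutes with refinement, and it generates $F$.
\end{corollary}

\begin{proof}
Every component of $X^{j+1}$ is birational to a component of $X^j$ or is swept out by a chain $P_\ell$. The first claim follows by descending induction from Gieseker's condition.

The other claims need only be checked near a generic point of the stratum of a band. By Lemmas~\ref{lem:band} and~\ref{lem:descent}, near this point we may remove the walls of nonintegral slope. The remaining walls define a flat nodal family over $\sB^j$, and Lemma~\ref{lem:node} applies.
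\end{proof}

\begin{proposition}\label{prop:open}
In a family of logarithmic sheaves on $\mathcal X\to\cT_C$, admissibility, semistability and stability are open conditions.
\end{proposition}

\begin{proof}
On a stratum of $\cT_C$ there are finitely many bands, so admissibility is constructible by Lemma~\ref{lem:band}. Slope (semi)stability is open in flat families, by Grothendieck's lemma. Generic base change for $\pi_{0*}$ then gives constructibility of the other two conditions.

For generization, take a family over a trait with admissible closed fiber. Let $\ell$ be a rational leaf, made into an edge of $X^j_R$. At a generic point of $Z_\ell$ in the closed fiber, $\pi_{j*}F$ is Cohen--Macaulay and generates $F$, by Lemma~\ref{lem:node}. If $t=0$, both properties pass to the generic points of $Z_\ell$ in the generic fiber, which is therefore admissible. In either case $\pi_{0*}F$ is flat over $R$ and commutes with base change in codimension one. So (semi)stability passes to the generic fiber.
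\end{proof}

\begin{lemma}\label{lem:simple}
Let $F$ be admissible and let $M$ be a line bundle on $X_0$. Then
\[
\Hom(F,F\otimes M)\to\Hom(\pi_{0*}F,\pi_{0*}F\otimes M)
\]
is injective. In particular, stable logarithmic sheaves are simple.
\end{lemma}

\begin{proof}
A map in the kernel vanishes on the components at the vertices of $\Delta$. If it vanishes at both ends of $P_\ell$, it kills all sections of $F|_{P_\ell}$, so it vanishes on $P_\ell$. By induction on faces it vanishes on every component.
\end{proof}

\section{Limits of stable sheaves}\label{sec:limits}

Fix a trait $R$ and a cylindrical arrangement $\Gamma$ with constants in $\Lambda$. We repeatedly use the following fact. An $R$-flat sheaf $G$ with torsion-free closed fiber consists of the sections of $G_K$ that lie in $G_\xi$ for every generic point $\xi$ of the closed fiber. We call the modules $G_\xi$ its \emph{lattices}.

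\subsection{Existence}

\begin{proposition}\label{prop:exist}
Let $F_K$ be a semistable logarithmic sheaf on the generic fiber of $X_{\Gamma,R}$. When $t\neq0$, this means a slope semistable torsion-free sheaf on $X_K$. After refining $\Gamma$, it extends to a family of semistable logarithmic sheaves over $R$.
\end{proposition}

\begin{proof}
Put $G_{j,K}=\pi_{j*}F_K$, and write $g$ for each map $X^{j+1}_R\to X^j_R$. We construct good sheaves $G_j$ extending $G_{j,K}$ on big open sets $U_j\subset X^j_R$, with $U_k=X^k_R$. They come with maps $g^*G_j\to G_{j+1}$ that are surjective at the generic points of the fibers over $\sB^{j+1}_R$. All such data can be pulled back, so we refine $\Gamma$ freely.

\smallskip\noindent\emph{Step 1: the vertices.}
Langton's theorem gives an $R$-flat extension of $G_{0,K}$ whose closed fiber is torsion-free and semistable modulo sheaves of codimension two. See~\cite{Lt}, and \cite[Theorem~2.B.1]{HL} or \cite[Theorem~5.1]{La14} for pure sheaves. The proof applies unchanged to $\mu_\theta$, since its numerator is additive, discretely valued, constant in flat families, and equal to the usual degree on sheaves of smaller dimension. This gives $G_0$.

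\smallskip\noindent\emph{Step 2: the new lattices.}
Suppose $G_j$ is given. By Corollary~\ref{cor:images} and Lemma~\ref{lem:flatten}, there is a big open set $U_{j+1}$ on whose generic fiber $G_{j+1,K}$ is good and compatible with refinement. If $j+1=k$ we take the whole space.

The generic points of the fibers of $X^{j+1}_R\to\sB_R^{j+1}$ map into $U_j$. At those lying over $K$, the map $g^*G_j\to G_{j+1,K}$ is surjective by Corollary~\ref{cor:images}. Let $G'\subset G_{j+1,K}$ be the image of $g^*G_j$, and apply both parts of Lemma~\ref{lem:flatten}. We obtain an open set $U'\subset U_{j+1}\cap g^{-1}U_j$, dense in every fiber, on which $G'$ is locally free and $G'_K=G_{j+1,K}$.

\smallskip\noindent\emph{Step 3: saturation.}
Define $G_{j+1}$ on $U_{j+1}$ to be the sheaf of sections of $G_{j+1,K}$ that lie in the lattices of $G'$. It receives the required map from $g^*G_j$. We claim that it is good after a refinement.

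It suffices to check this over each of finitely many affine open sets. Such a set contains only finitely many generic points of fibers. By prime avoidance there is a function $h$, vanishing at none of them, such that $\{h\neq0\}\subset U'$ and $G'$ is free there. For large $a$, a basis gives a map
\[
G_{j+1,K}\to E_K,\qquad E=h^{-a}\cO^{r}.
\]
It is injective on each fiber over $\sB^{j+1}_K$, because the fibers of $G_{j+1,K}$ are torsion-free. Its cokernel $Q_K$ is therefore flat.

By Lemma~\ref{lem:flatten}, after a refinement the image $Q$ of $E$ in $Q_K$ is flat over $\sB^{j+1}_R$. The kernel of $E\to Q$ is then flat, and its fibers embed in those of $E$, so it is good. It agrees with $G'$ where $h\neq0$, so it equals $G_{j+1}$.

\smallskip\noindent\emph{Step 4: the closed fiber.}
Put $F=G_k$. Given a leaf, refine so that it is an edge at the appropriate level. Let $z$ be a point of codimension one in the closed fiber of $X^j_R$. Either $g$ is an isomorphism near $z$, or $g^{-1}(z)$ is a chain $P_\ell$. On such a chain $G_{j+1}$ is generically generated by sections on each component. Its summands there have nonnegative degree, so it is globally generated on the chain.

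In both cases $G_j\subset g_*G_{j+1}$, with equality on the punctured spectrum of the two-dimensional local ring at $z$. Since $G_j$ has depth two, they are equal. By Lemma~\ref{lem:node}, the sheaf $G_{j+1}$ satisfies Gieseker's condition on $P_\ell$. The later maps in the tower are isomorphisms near $P_\ell$, so the same equality shows that $F=G_{j+1}$ there. The closed fiber $F_0$ is therefore admissible. Finally, $\pi_{0*}F_0$ agrees in codimension one with the closed fiber of $G_0$, so $F_0$ is semistable.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
Let $F$ and $F'$ be families of stable logarithmic sheaves on $X_{\Gamma,R}$ with $F_K=F'_K$. Then $F'=\varpi^aF$ for some integer $a$.
\end{proposition}

\begin{proof}
Scale $F$ so that its lattices at the vertices of $\Delta$ are contained in those of $F'$, but are not all contained in those of $\varpi F'$. On a big open set we get a map $\pi_{0*}F\to\pi_{0*}F'$ that is nonzero on the closed fiber. By Lemma~\ref{lem:node}, the closed fibers there are stable with the same slope. The map is thus an isomorphism at their generic points, so the lattices at the vertices of $\Delta$ agree.

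Any other vertex $p$ of $\Gamma$ lies on a leaf $\ell$ that is an edge of some $X^j_R$. By induction on faces, the lattices agree at the ends of $\ell$. At a generic point of $Z_\ell$ in the closed fiber, $\pi_{j*}F$ and $\pi_{j*}F'$ have torsion-free closed fibers and the same lattices, so they are equal. They generate $F$ and $F'$ along $P_\ell$. Hence the lattices agree at $p$, and $F=F'$.
\end{proof}

\section{Arrangements from Chern classes}\label{sec:convex}

Let $\mathcal S$ be the set of semistable logarithmic sheaves of class $\bv$ on expansions of $X_0$. In this section and the next, all bounds are uniform over $\mathcal S$ and over the points of $\Delta$. Semistability is used only to bound $\mu_{\max}(\pi_{0*}F)$, so we replace $H$ by a very ample multiple.

\subsection{Canonical functions and masses}
For a family of arrangements $\cT$, let $\fM_\cT$ be the stack of semistable sheaves of class $\bv$ on the fibers of $\mathcal X\to\cT_C$. By Proposition~\ref{prop:open} it is open in the algebraic stack of all coherent sheaves. A geometric point $x$ over the stratum of $\sigma$ and an interior point $u\in\sigma$ determine an element $(\Gamma_u,F_x)$ of $\mathcal S$.

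\begin{definition}
A function $a\colon\mathcal S\to\QQ$ is \emph{canonical} if it is constant on equivalence classes and the following hold for every $\cT$ and $x$.
\begin{enumerate}[(i)]
\item The function $u\mapsto a(\Gamma_u,F_x)$ extends to a continuous rational piecewise affine function $a_x$ on $\sigma$.
\item If $x'$ is a generization of $x$ lying over a nonzero face $\sigma'$, then $a_{x'}=a_x|_{\sigma'}$.
\end{enumerate}
A \emph{canonical arrangement} is a finite list of hyperplanes $w=a(F)$, with each $w$ fixed and each $a$ canonical and bounded.
\end{definition}

Fix a level $j$. A \emph{test bundle} is a line bundle
\[
N=H^e\otimes\cO(\phi),\qquad\phi=\max(w_1+b_1,\dots,w_s+b_s),
\]
where the $w_i$ are integral linear forms of level $j$, the $b_i$ are rational, and each $H^e\otimes\cO(w_i)$ is very ample on $X_0$. It is a quotient of the sum of these bundles, so it is globally generated. Its \emph{shape} is the list $(e;w_1,\dots,w_s)$. We write $N_{w,y}$ for a test bundle with $\phi=\max(w,y)$. The product of the $N_{w,y}$ over an arrangement is ample on the corresponding expansion.

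For $c\in\Delta_j$, refine $\Gamma$ so that $c$ is a vertex of $\Gamma_j$, and let $X_c\subset X_\Gamma$ be the union of the components $X_p$ with $q_j(p)=c$. Fix $\alpha=\pm\ch_l(F)$ with $l\geq1$, and put $d=n-l$. The \emph{mass} at $c$ of test bundles $N_1,\dots,N_d$ is
\[
\mu_c(N_1,\dots,N_d)=\int_{X_c}\alpha\, N_1\cdots N_d .
\]
It does not depend on the sufficiently fine $\Gamma$ used to compute it. By~\eqref{eq:sym}, the total mass $\sum_c\mu_c$ depends only on $\bv$ and the shapes.

Let $\cH$ be an arrangement of level $j$. We call a mass \emph{movable for $\cH$} if there is a vector $v\neq0$ tangent to the cell of $c$ in $\cH$, and also to its cell in the subdivision on which each $\phi$ is affine.

\subsection{The convexity argument}

\begin{proposition}\label{prop:convex}
Let $\cH$ be a canonical arrangement of level $j$. Assume:
\begin{enumerate}
\item[(P)] every mass that is movable for $\cH$ is nonnegative;
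\item[(L)] for each choice of shapes, the masses are bounded below.
\end{enumerate}
Then for each choice of shapes the masses are bounded. Moreover, there is a canonical arrangement $\cH'\supset\cH$ of level $j$ such that every mass of products of bundles $N_{w,y}$ that is movable for $\cH'$ is zero.
\end{proposition}

\begin{proof}
Negative masses occur only at vertices of the common refinement of $\cH$ and the subdivisions of the test bundles. The number of these vertices is bounded and the total mass is fixed. This gives the first claim.

\smallskip\noindent\emph{Step 1: weights of cells.}
Choose a cylindrical $\Gamma\supset\cH$ on which $F$ is defined. For an $i$-dimensional cell $\gamma$ of $\Gamma_j$ in $\Delta_j$, put $[\gamma]=\sum m_{\gamma'}[X_{\gamma'}]$. Here $\gamma'$ runs over the cells of $\Gamma$ that map bijectively to $\gamma$, and $m_{\gamma'}$ is the index of the map of tangent lattices.

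Suppose that $c$ is interior to $\gamma$ and lies on the hyperplane $w_a=y_a$ exactly for $a\leq i$. Computing degrees on the toric fibers of the new components gives
\begin{equation}\label{eq:weight}
\mu_c(N_{w_1,y_1},\dots,N_{w_d,y_d})=\big|\det(w_1,\dots,w_i)|_\gamma\big|\cdot\int_{[\gamma]}\alpha\, A_{i+1}\cdots A_d .
\end{equation}
Each $A_b$ is a very ample bundle on $X_0$ of the form $H^e\otimes\cO(w)$. If $c$ lies on fewer than $i$ of the hyperplanes, the mass is zero. For general $y$, these are the only cases up to reordering.

Call $\gamma$ \emph{free} if it has smaller dimension than the cell of $\cH$ containing it. In that case choose $v$ tangent to that cell but not to $\gamma$, and choose $w_1,\dots,w_i$ vanishing on $v$ with nonzero determinant. Then (P) shows that every integral on the right of~\eqref{eq:weight} is nonnegative. For large $e'$, the bundle $H^{e'}\otimes A_b^{-1}$ has the same form as $A_b$. So all these integrals vanish if the \emph{weight} $\int_{[\gamma]}\alpha H^{d-i}$ does.

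A positive weight is at least $1/l!$. Taking the $w_a$ to be coordinates in~\eqref{eq:weight}, the first claim bounds the Pl\"ucker coordinates of every free cell of positive weight. There is thus a finite set $W$ of integral forms, independent of $F$, such that the tangent space of each such cell is cut out by forms in $W$.

\smallskip\noindent\emph{Step 2: a convex function.}
Choose $i\leq d$, a form $w_0\in W$, and coordinates $w_1,\dots,w_i$ of $\RR^j$. There are finitely many choices. For $y\in\QQ^{i+1}$ put $\phi_a=\max(w_a,y_a)$ and $N_a=H^e\otimes\cO(\phi_a)$. Let $\Omega$ be a test bundle of fixed shape, built from the hyperplanes of $\cH$, that is ample on $X_\cH$. For an integer $M$ set
\[
\beta=l!\,(\alpha+M\Omega^l)\,H^{d-i}.
\]

We claim that for large $M$ and general $y$, every number $\int_{X_c}\beta\prod_{b\neq a}N_b$ is nonnegative. If the cell $\gamma$ of $c$ is free, this follows from Step 1. Otherwise the $\alpha$ term is bounded below by (L), and the $\Omega^l$ term is a nonnegative integer. So it is enough to show that the first vanishes when the second does. The image of $[\gamma]$ in $X_\cH$ is supported on a union of strata of pure dimension $n-\dim\gamma$, each occurring with positive multiplicity, and this union contains the images of all the $X_{\gamma'}$. Since $\Omega$ is ample there, the $\Omega^l$ term vanishes only if a general complete intersection of the $A_b$ misses this union. Then the $\alpha$ term vanishes too.

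Now define
\[
f(y)=\sum_{a=0}^i\ \sum_p\phi_a(p)\int_{X_p}\beta\cdot N_0\cdots N_{a-1}\cdot(eH)^{i-a}.
\]
This is piecewise affine, and it is continuous by conservation of number. By~\eqref{eq:sym} it does not depend on the ordering of the $N_a$. Placing $N_a$ last, we find
\[
\frac{\partial f}{\partial y_a}=\sum_{w_a(c)<y_a}\ \int_{X_c}\beta\prod_{b\neq a}N_b .
\]
So $f$ is convex in each variable separately. Every wall between two of its domains of linearity is transverse to some coordinate direction. Thus $f$ is convex across every wall, and hence convex. Its gradients are lattice points in a box $\prod_a[0,M_a]$, where the totals $M_a$ depend only on $\bv$ and the shapes.

\smallskip\noindent\emph{Step 3: the new hyperplanes.}
For a lattice point $m$ of the box let $f^*(m)=\sup_y(m\cdot y-f(y))$. By the formula for the derivatives, the supremum is attained with each $y_a$ in $w_a(\Delta)$. Let $\mathbf e_0$ be the first basis vector. Define $\cH'$ by adding to $\cH$ all the hyperplanes
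\[
w_0=f^*(m+\mathbf e_0)-f^*(m),
\]
for all choices in Step 2 and all $m$ such that $m$ and $m+\mathbf e_0$ lie in the box. Their number is fixed and their constants are bounded.

The constants are canonical. Indeed, let $x$ be a point of $\fM_\cT$ over $\sigma$. Since $\cH$ is canonical, the space of pairs $(u,y)$ splits into finitely many polyhedra on which the combined arrangement has constant type and affine vertices. On each of them the intersection numbers are constant, so $f$ is affine. By conservation of number, $f$ is continuous for $u$ in the interior of $\sigma$. It is therefore Lipschitz there, and extends continuously to $\sigma$. A generization $x'$ and an interior point $u'\in\sigma'$ are realized by a trait with $u\equiv u'\bmod\epsilon$. Conservation of number on this trait shows that the extension restricts to the function for $x'$. These properties pass to the supremum over a fixed box.

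Let $\gamma$ be a free $i$-dimensional cell of positive weight, and let $w_0\in W$ take the constant value $b$ on it. Choose $w_1,\dots,w_i$ to restrict to coordinates on $\gamma$. For $(y_1,\dots,y_i)$ general in the image of $\gamma$, the derivative $\partial f/\partial y_0$ jumps at $y_0=b$. At such a point $y$, the function $f$ has two integral subgradients $m$ and $m+\mathbf e_0$. Both suprema are attained at $y$, so $f^*(m+\mathbf e_0)-f^*(m)=b$. We conclude that \emph{the affine span of $\gamma$ is an intersection of hyperplanes of $\cH'$}.

\smallskip\noindent\emph{Step 4: vanishing.}
By multilinearity, it is enough to treat a mass $\mu_c(N_{w_1,y_1},\dots,N_{w_d,y_d})$ that is movable for $\cH'$ in a direction $v$. Perturb $y$ to be general. By conservation of number, the mass is a sum of terms~\eqref{eq:weight} at points $c'$ near $c$. The vector $v$ is tangent to the cell of $c'$ in $\cH'$, and to each test hyperplane through $c'$. If the determinant in~\eqref{eq:weight} is nonzero, then $v$ is not tangent to $\gamma$. So $\gamma$ is free, and by Step 3 its weight is zero. Every term therefore vanishes.
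\end{proof}

\section{Boundedness}\label{sec:bounded}

\subsection{Local models}
Fix a level $j$. By a \emph{fan} we now mean a complete projective fan $\Sigma$ in $\RR^j$ that refines the hyperplanes $u_i=0$ and $u_1+\dots+u_j=0$. For $c\in\Delta_j$, let $V_c$ be the union of the components over $c$ in the expansion given by $q_j^{-1}(c+\Sigma)$. It is the union of normal varieties $V_p$, indexed by the points $p\in\Delta^{(j)}$ over $c$. It carries a very ample test bundle $\cO(1)$ of fixed shape. As a polarized scheme, $V_c$ depends only on $\Sigma$ and on the face of $c$.

For fine $\Gamma$ there are maps $X_c\to V_c$ and $X_p\to V_p$. Let $G_c$ and $F_p$ be the direct images of $F|_{X_c}$ and $F|_{X_p}$. They are torsion-free, by the argument of Corollary~\ref{cor:images}. Given finitely many shapes, we may choose $\Sigma$ so that test bundles of these shapes restrict on $X_c$ to pullbacks of finitely many globally generated bundles on $V_c$.

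Let $v\neq 0$ be tangent to the face of $c$. Choose hyperplanes through $c$ that cut out the line in direction $v$, and let $V_{c,v}$ be the union of the strata over the resulting edge. It has dimension $n-1$, and there is a map $\rho\colon X_c\to V_{c,v}$. If a mass is movable in direction $v$ and we use enough hyperplanes, its test bundles are pulled back from globally generated bundles on $V_{c,v}$. Conversely, $V_{c,v}$ carries an ample product of bundles $N_{w,y}$ with $w(v)=0$.

Finally, let $p\in\Delta$ and let $v\neq0$ be tangent to its face. The direction $v$ gives a free action of $\Gm$ on $X_p^\circ$. For suitable $\Gamma$, the closures of the orbits form a $\PP^1$-bundle over $X_p^\circ/\Gm$. Let $E(p,v)$ be the restriction of $F$ to a generic fiber. We say that $v$ is \emph{free at $p$} for an arrangement $\cH$ if it is tangent to the cell of $p$ in the subdivision of $\Delta$ by $\cH$.

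\begin{lemma}\label{lem:surface}
Let $S\subset X_c$ be a general complete intersection of $n-2$ globally generated line bundles $N_i$ pulled back from the image of $X_c$ in $X^j$. Let $\partial S$ be the reduced curve where $S$ meets the other components of $X_\Gamma$. Let $D\subset\partial S$ be a union of components, with ideal $\cI_D$, and put $\mathcal F=F|_S\otimes\cI_D$. Then $\pi_{j*}\mathcal F$ is torsion-free, $R^1\pi_{j*}\mathcal F$ has finite length, and $R^2\pi_{j*}\mathcal F=0$. Moreover, with $\kappa=K_{X/C}+\sum N_i$,
\begin{equation}\label{eq:RR}
\chi(\mathcal F)=\int_S\ch_2(F)+c_1(F)\cdot\big(\tfrac12\partial S-D-\tfrac12\kappa\cap[S]\big)+r\chi(\cI_D).
\end{equation}
\end{lemma}

\begin{proof}
Push forward one step of the tower at a time. Each step has fibers of dimension at most one. Away from finitely many points it is an isomorphism or contracts chains satisfying Gieseker's condition. So each step preserves torsion-freeness and has $R^1$ of finite length.

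On each component of $S$, the canonical divisor plus the reduced toroidal boundary is $\kappa$. Adding up the components and subtracting the double curves, the one-dimensional part of the Todd class of $S$ is $\frac12(\partial S-\kappa\cap[S])$. Now apply Riemann--Roch~\cite[Theorem~18.3]{Ful} to the perfect complex $F$.
\end{proof}

\subsection{Climbing the tower}
Consider the following statements.
\begin{enumerate}
\item[$(\mathrm G_j)$] For every fan of level $j$, the sheaves $F_p$ have bounded degree, and there is an $m$ such that each $F_p^{\vee\vee}(m)$ is generically generated by global sections.
\item[$(\mathrm T_j)$] There is a canonical arrangement of level $j$ such that $E(p,v)$ is trivial whenever $p\in\Delta^{(j)}$ and $v$ is free at $p$.
\item[$(\mathrm S_j)$] For every fan of level $j$ there is an $m$ such that each $G_c(m)$ has sections, defined outside codimension three, that generate it in codimension at most one.
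\item[$(\mathrm N_j)$] There is a canonical arrangement of level $j$ such that $E(p,v)$ is globally generated whenever $p\in\Delta^{(j+1)}$ and $v$ is free at $p$.
\end{enumerate}

Statement $(\mathrm N_0)$ is part of admissibility. For $(\mathrm S_0)$ we have $G_c=\pi_{0*}F$. Semistability bounds $\mu_{\max}$, and Lemma~\ref{lem:surface} gives $a_1(G_c)=a_1(F)$ and $a_2(G_c)\geq a_2(F)$. So Lemma~\ref{lem:tool}(i) applies. The next two lemmas then prove $(\mathrm G_k)$ and $(\mathrm T_k)$ by induction.

\begin{lemma}\label{lem:c1}
Statements $(\mathrm S_{j-1})$ and $(\mathrm N_{j-1})$ imply $(\mathrm G_j)$ and $(\mathrm T_j)$.
\end{lemma}

\begin{proof}
Given a fan $\Sigma$ of level $j$, choose a fan $\Sigma'$ of level $j-1$ that contains the images of its rays as cones. Let $p\in\Delta^{(j)}$ and $c'=q_{j-1}(p)$. Since $p$ has at most two indices greater than $j-1$, the interior of $V_p$ is a torus bundle over a stratum of codimension at most one in $V_{c'}$.

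A boundary divisor of $V_p$ corresponds to an edge at $p$. Either this edge lies over a ray of $\Sigma$ and has at most two indices greater than $j-1$, or it lies in a fiber of $q_j$ and has at most three. In both cases the divisor dominates a stratum of codimension at most two in $V_{c'}$.

The sections provided by $(\mathrm S_{j-1})$ are therefore regular in codimension one on $V_p$, and they generate at its generic points. They are sections of $F_p^{\vee\vee}$ twisted by a fixed divisor. This proves the generation statement in $(\mathrm G_j)$. In particular, $c_1(F_p(m))$ is effective.

Now apply Proposition~\ref{prop:convex} at level $j$, with $\alpha=c_1(F)$ and the arrangement of $(\mathrm N_{j-1})$. Computing on a general complete intersection curve in $V_c$, a mass equals
\[
\sum_pc_1(F_p)N_1\cdots N_{n-1}+(\text{degrees of $F$ on chains }P_\ell).
\]
The degrees on chains are nonnegative, so (L) holds. A movable mass is the degree of $F$ on finitely many general fibers of $\rho$. It is thus a sum of degrees of bundles $E(p,v)$ with $v$ free, and (P) follows from $(\mathrm N_{j-1})$.

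Boundedness of masses now bounds the degrees of the $F_p$. For the new arrangement, take the $N_i$ ample on $V_{c,v}$. The vanishing of the mass shows that each $E(p,v)$ has degree zero. It is globally generated, so it is trivial.
\end{proof}

\begin{lemma}\label{lem:c2}
For $j<k$, statements $(\mathrm G_j)$ and $(\mathrm T_j)$ imply $(\mathrm S_j)$ and $(\mathrm N_j)$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:convex} at level $j$, with $\alpha=-\ch_2(F)$ and the arrangement of $(\mathrm T_j)$.

\smallskip\noindent\emph{Condition (L).}
Let $\bar S\subset V_c$ be a general complete intersection of the test bundles, and let $S\subset X_c$ be its preimage. Take $D=\emptyset$ or $D=\partial S$ in Lemma~\ref{lem:surface}, and let $\bar{\mathcal F}$ be the direct image of $\mathcal F$ on $\bar S$. The map $\pi_j(S)\to\bar S$ is a birational map of surfaces, so the lemma shows that $\bar{\mathcal F}$ is torsion-free and that $\chi(\mathcal F)\leq\chi(\bar{\mathcal F})$.

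The sheaf $\bar{\mathcal F}$ embeds in $\bigoplus_pF_p^{\vee\vee}|_{\bar S}$. In codimension one, the cokernel lies on the double and boundary curves and has multiplicity at most $r$. By $(\mathrm G_j)$, after a fixed twist the summands are generically generated, and their first Chern classes are restrictions of effective divisors of bounded degree. So $a_1$ and $\mu_{\max}$ of $\bar{\mathcal F}$ are bounded. By Theorem~\ref{thm:langer}, $\chi(\mathcal F)$ is bounded above.

Adding the two instances of~\eqref{eq:RR} gives
\begin{equation}\label{eq:sum}
\chi(F|_S)+\chi(F|_S\otimes\cI_{\partial S})=2\int_S\ch_2(F)-\int_Sc_1(F)\kappa+r\big(\chi(\cO_S)+\chi(\cI_{\partial S})\big).
\end{equation}
The second term on the right is bounded, since the classes $c_1(F_p)$ are bounded and $F$ has degree between $0$ and $r$ on each chain. The third is unchanged by subdivision, by inclusion--exclusion over strata, so it is bounded too. Hence $\int_S\ch_2(F)$ is bounded above, which is (L).

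\smallskip\noindent\emph{Condition (P).}
Suppose the mass is movable in direction $v$. Let $B\subset V_{c,v}$ be a general complete intersection curve of the test bundles, and let $\rho\colon S\to B$ be its preimage. The boundary $\partial S$ consists of two curves $S_+$ and $S_-$, lying over the edges at $c$ in the directions $\pm v$, and of orbit closures in fibers of $\rho$. Each of $S_\pm$ is a copy of $B$ with chains $P_\tau$ inserted at its nodes.

By $(\mathrm T_j)$, the sheaf $F$ is trivial on a general fiber of $\rho$. It also has degree zero on the orbit closures in $\partial S$, because these are covered by general orbits at nearby points of $\Delta^{(j)}$, where the direction is still free. Moreover $\kappa$ is pulled back from $B$, and inclusion--exclusion gives $\chi(\cO_S)=\chi(\cO_B)=\chi(\cO_{S_\pm})$. So~\eqref{eq:RR} gives
\[
\chi(F|_S\otimes\cI_{S_+})+\chi(F|_S\otimes\cI_{S_-})=2\int_S\ch_2(F).
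\]
The two sheaves on the left restrict to $\cO(-1)^r$ on general fibers. By Lemma~\ref{lem:surface}, each has $\rho_*=0$ and $R^2\rho_*=0$, while $R^1\rho_*$ has finite length. Both Euler characteristics are thus nonpositive, which is (P). If the mass is zero, then $R\rho_*(F|_S\otimes\cI_{S_+})=0$.

\smallskip\noindent\emph{Proof of $(\mathrm S_j)$.}
Take all the test bundles to be $\cO(1)$. By the proposition, the right side of~\eqref{eq:sum} is bounded. Both terms on the left are bounded above, so both are bounded below. Hence $a_2(G_c)\geq\chi(F|_S)$ is bounded below. The embedding $G_c\subset\bigoplus F_p^{\vee\vee}$ bounds $a_1$ and $\mu_{\max}$ as before, and Lemma~\ref{lem:tool}(i) applies.

\smallskip\noindent\emph{Proof of $(\mathrm N_j)$.}
Use the new arrangement $\cH'$. Let $v'$ be free at $p\in\Delta^{(j+1)}$. By $(\mathrm T_j)$ we may assume $p\notin\Delta^{(j)}$, so $p$ lies on a leaf over $c=q_j(p)$. By admissibility we may assume that $v=q_j(v')$ is nonzero.

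Take the test bundles ample on $V_{c,v}$. The curve $B$ then has a node $z$ at a general point of the image of any given component of $X_p$. The mass is zero, so near $z$ every section of $F|_{S_+}$ lifts to $S$. By Lemmas~\ref{lem:band} and~\ref{lem:node}, these sections generate $F$ along $S_+$. The surface $\rho^{-1}(z)\cap X_p$ meets $S_+$, so $F$ is generically generated by sections on it. This surface is the closure of a general orbit of the two-dimensional torus spanned by $v'$ and the leaf. Therefore $E(p,v')$ is generically generated, and hence globally generated.
\end{proof}

\subsection{The higher Chern classes}
We now work at level $k$, starting from the arrangement of $(\mathrm T_k)$. Let $v$ be free at $p$, and let $\rho$ denote the $\PP^1$-bundle over $X_p^\circ/\Gm$. Twist $F$ by minus one of its two boundary sections. The sheaf $\rho_*F(-1)$ is torsion-free and generically zero, so it vanishes. Put
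\[
\cD(p,v)=R^1\rho_*F(-1).
\]
This is the obstruction in Lemma~\ref{lem:descent}.

Suppose that $p$ is interior to a cell $\gamma$ of a subdivision on which $F$ is defined, and that $v$ is not tangent to $\gamma$. The orbit closures in $X_p$ are then cyclic covers of those in $X_\gamma$. The direct image of $\cO(-1)$ under such a cover is a sum of copies of $\cO(-1)$. Therefore:
\begin{equation}\label{eq:bad}
\text{the obstruction on $X_\gamma^\circ/\Gm$ is zero or has dimension }\dim\cD(p,v)-\dim\gamma .
\end{equation}

\begin{lemma}\label{lem:higher}
For $2\leq l\leq n+1$ there is a canonical arrangement $\cH$ with the following properties.
\begin{enumerate}[(i)]
\item If $v$ is free at $p$, then $\dim\cD(p,v)\leq n-l$.
\item For every smooth fan refining the linear parts of $\cH$, the degrees of $\ch_1(F_p),\dots,\ch_{l-1}(F_p)$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
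The case $l=2$ follows from $(\mathrm G_k)$ and $(\mathrm T_k)$. Assume the statement for some $l\leq n$. We apply Proposition~\ref{prop:convex} to $\cH$, with $\alpha=-\ch_l(F)$ and $d=n-l$.

\smallskip\noindent\emph{Condition (L).}
Choose a fan $\Sigma$ as in (ii) for which the test bundles are pulled back from $V_p$. The map $X_p\to V_p$ is obtained by cutting $\Sigma$ by one hyperplane at a time. Each new wall has positive dimension, and the directions in the cone that it cuts are free at its interior points near $p$. By (i), \eqref{eq:bad} and Lemma~\ref{lem:descent}, at each step $F$ descends away from a closed set of dimension less than $d$. So $F|_{X_p}$ is the derived pullback of $F_p$ outside a closed subset of $V_p$ of dimension less than $d$. A general complete intersection of $d$ test bundles misses this set, and hence
\begin{equation}\label{eq:compare}
\mu_p(N_1,\dots,N_d)=-\ch_l(F_p)N_1\cdots N_d .
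\end{equation}
Now (L) follows from (ii), $(\mathrm G_k)$ and Lemma~\ref{lem:tool}(ii).

\smallskip\noindent\emph{Condition (P).}
Suppose the mass is movable in direction $v$. After toroidal modifications, we may assume that $V_{p,v}$ is smooth and that $\rho\colon X_p\to V_{p,v}$ has one-dimensional fibers. Then $\rho$ is flat. Let $B\subset V_{p,v}$ be a general complete intersection of the test bundles, and put $S=\rho^{-1}(B)$, which has dimension $l$.

By (i) and~\eqref{eq:bad}, the variety $B$ misses the obstructions on the boundary strata and meets the support of $\cD=\cD(p,v)$ in finitely many points. By Lemma~\ref{lem:descent}, the map $\rho^*R\rho_*F\to F$ on $S$ is an isomorphism away from the fibers over these points. By the resolution of the diagonal of $\PP^1$, its cone is $\rho^*(\cD|_B)\otimes\cO(-1)$. The top Chern character of a complex pulled back from $B$ vanishes, so
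\[
-\int_S\ch_l(F)=\operatorname{length}(\cD|_B)\geq0.
\]

Now pass to the arrangement $\cH'$ of the proposition, and take the test bundles ample on the unmodified $V_{p,v}$. The length is zero, so $\dim\cD(p,v)<d$. This is (i) for $l+1$. Boundedness of masses and~\eqref{eq:compare} give (ii) for $l+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\cH$ be the arrangement of Lemma~\ref{lem:higher} for $l=n+1$. Then $\cD(p,v)=0$ whenever $v$ is free at $p$. Represent $F$ on an arrangement containing $\cH$, and remove the other hyperplanes one at a time. By~\eqref{eq:bad} and Lemma~\ref{lem:descent}, at each step $F$ descends to a transverse sheaf. This sheaf is torsion-free on strata, because its pullback is.
\end{proof}

\begin{corollary}\label{cor:finite}
For every family of arrangements $\cT$, the stack $\fM_\cT$ is of finite type.
\end{corollary}

\begin{proof}
Over $C\setminus0$ this is Theorem~\ref{thm:langer}. Over each of the finitely many other strata, the scheme $X_\Gamma$ is fixed. Choose a smooth fan refining the linear parts of both $\Gamma$ and $\cH$. By Lemmas~\ref{lem:higher} and~\ref{lem:tool}(ii), the sheaves $F_p$ are bounded. Their direct images on the components of $X_\Gamma$ are the restrictions of $F$, so the restrictions of $F$ to all strata are bounded. By flatness, $F$ is the kernel of a map from the sum of its restrictions to the components to the sum of its restrictions to the double loci. Kernels of maps between bounded sheaves are bounded.
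\end{proof}

\section{Assembling the pieces}\label{sec:assemble}

\subsection{The moduli stack}
Let $w_i=a_i(F)$, for $1\leq i\leq N$, be the canonical arrangement of Theorem~\ref{thm:B}. Choose a cube in $\RR^N$ containing all values of $a=(a_i)$. For $u$ in the cube, let $\Gamma_u$ be the cylindrical closure of the arrangement with forms $w_i$ and constants $u$. After subdividing the cone over the cube and changing the lattice, this is a family of arrangements $\cT$.

For a point $x\in\fM_\cT$ over a nonzero cone $\sigma$, consider the closed polyhedral set
\[
\operatorname{Fix}(x)=\{u\in\sigma: a_x(u)=u\}.
\]
The function $a_x$ is locally constant in $x$ along each stratum. By Corollary~\ref{cor:finite}, only finitely many such sets occur. Subdivide $\cT$ so that each is a union of cones. Subdivision only restricts the functions $a_x$, so afterwards:
\begin{equation}\label{eq:fix}
\text{if $\operatorname{Fix}(x)$ meets the interior of $\sigma$, then $\operatorname{Fix}(x)=\sigma$.}
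\end{equation}
This remains true under further subdivision.

Define $\fM\subset\fM_\cT$ to consist of the points over $C\setminus0$ and the points with $\operatorname{Fix}(x)=\sigma$. In other words, we require the sheaf to lie on its own canonical expansion.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The locus $\fM$ is constructible and stable under generization, because the $a_i$ are canonical. It is therefore open, and it is of finite type by Corollary~\ref{cor:finite}. By Theorem~\ref{thm:B}, any $F\in\mathcal S$ is defined on $\Gamma_u$ for $u=a(F)$. By~\eqref{eq:fix} it gives a point of $\fM$. This proves (i).

Over $C\setminus0$ the valuative criteria are Langton's theorem, so we consider only traits.

\smallskip\noindent\emph{Existence.}
Take a $K$-point of $\fM$. If $t=0$, choose an interior point $u'$ of its cone, so that $a(F_K)=u'$. By Proposition~\ref{prop:exist}, the sheaf extends to a semistable family $F$ on some $X_{\Gamma,R}$. Evaluating the piecewise affine functions $a_i$ for the closed fiber gives a point $u\in\Lambda^N$. If $t=0$, then $u\equiv u'\bmod\epsilon$, since the $a_i$ are canonical.

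Refine $\Gamma$ so that there is a map $\pi\colon X_{\Gamma,R}\to X_{\Gamma_u,R}$. By Theorem~\ref{thm:B}, the closed fiber of $F$ is the pullback of a logarithmic sheaf along $\pi$. By base change, $R\pi_*F$ is then an $R$-flat sheaf with that closed fiber. It is a family of logarithmic sheaves by openness, and its pullback is $F$ by Nakayama's lemma. We obtain an $R$-point of $\fM_\cT$ extending the given $K$-point. Its closed point lies in $\fM$ by~\eqref{eq:fix}. This proves (ii).

\smallskip\noindent\emph{Separatedness.}
By Lemma~\ref{lem:simple}, the stable locus is a $\Gm$-gerbe over a stack $\cM$ that is representable over $\cT_C$. Take two $R$-points of $\cM$ and an isomorphism over $K$. Represent their images in $\cT_C$ by $\Lambda$-valued points $u_1$ and $u_2$.

If $t=0$, we can choose $u_1\equiv u_2\bmod\epsilon$. The generic points in $\cT_C$ are then identified, and the given isomorphism differs from this identification by a $K$-point of the stabilizer, which is a subgroup of a torus. Such a point is the product of an $R$-point and a cocharacter evaluated at $\varpi$. The first extends over $R$, and the second can be absorbed in the $\epsilon$-part of $u_2$. So we may assume that the isomorphism is the identity on the generic expansion.

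By Proposition~\ref{prop:unique}, after scaling, the isomorphism of sheaves extends over a common refinement. The closed fibers are thus equivalent, and they have the same value of $a$. By the definition of $\fM$, this gives $u_1=u_2$. Pullback to a refinement is fully faithful, so the isomorphism extends over $R$.

Thus $\cM$ is separated over $C$. Its stabilizers are proper subgroup schemes of tori in the sense of being complete, so they are finite, and $\cM$ is Deligne--Mumford. This proves (iii). The statement on coprime rank and degree was observed after Definition~\ref{def:stable}.
\end{proof}

\subsection{Fixing the determinant}
Let $\Phi\to\cT_C$ be the \'etale space of the constructible sheaf of piecewise linear functions modulo constants. A point of $\Phi$ over $\sigma$ is a choice of integer slopes on the cells of the dual complex of $X_{\Gamma_u}$ that integrates to a function $\phi$ for every $u\in\sigma$. Over $C\setminus0$ there is only the zero function.

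Let $\operatorname{Pic}$ be the relative Picard space of $\mathcal X\to\cT_C$. Map $\Phi$ to it by $\phi\mapsto L\otimes\cO(\phi)$, map $\cM$ to it by the determinant, and define
\[
\cM_L=\cM\times_{\operatorname{Pic}}\Phi .
\]

\begin{lemma}\label{lem:det}
After subdividing $\cT$, the map $\cM_L\to\cM$ is a closed immersion.
\end{lemma}

\begin{proof}
Let $\Omega$ be ample on $X_\Gamma$. For any number $b$ we have
\[
\sum_{\phi(p)\leq b}\int_{X_p}c_1(\cO(\phi))\,\Omega^{n-1}=\sum_e\operatorname{slope}_e(\phi)\int_{X_e}\Omega^{n-1}.
\]
Here $p$ runs over vertices of the dual complex, and $e$ over the edges leading from $\{\phi\leq b\}$ to $\{\phi>b\}$. Every term on the right is positive. Hence $\phi$ is constant if $\cO(\phi)$ is trivial, and $\Phi\to\operatorname{Pic}$ is a monomorphism.

Since $\cM$ is of finite type, the formula also shows that only finitely many choices of slopes can give $\det F\cong L\otimes\cO(\phi)$, for any $u$. So our map is of finite type. For each of these choices, the set of $u\in\sigma$ where it integrates to a function is cut out by linear equations. Subdivide $\cT$ so that these sets are unions of cones.

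It remains to check the valuative criterion, which is standard away from $0$. Take a trait in $\cM$, lying over a $\Lambda$-valued point $u$, with $\det F_K\cong L\otimes\cO(\phi_K)$. On a refinement, $\cO(\phi_K)$ extends over $R$, and $\det F\otimes L^{-1}\otimes\cO(-\phi_K)$ has a trivializing section on the generic fiber. Each irreducible component of the total space is normal and toroidal. On it, the divisor of the section is supported on the closed fiber, so it is given by a piecewise linear function. These functions record the orders of a single section, so they agree where components meet.

Thus $\det F\cong L\otimes\cO(\phi)$ for a function $\phi$ extending $\phi_K$. This bundle has degree zero on the curves contracted by the refinement, so $\phi$ is affine on the cells of $\Gamma_u$. By our choice of subdivision, its slopes integrate over the whole cone of $u$. It therefore defines the required $R$-point of $\Phi$. A proper monomorphism is a closed immersion.
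\end{proof}

\subsection{Virtual classes}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Logarithmic sheaves are perfect. So by Theorem~\ref{thm:A}, the stack $\cM$ is open in the relative moduli space of simple perfect complexes on the flat projective family $\mathcal X\to\cT_C$. The derived stack of perfect complexes has tangent complex $R\!\Hom(F,F)[1]$, and the determinant extends to a derived morphism whose derivative is the trace~\cite{STV}. Since $\Phi$ is \'etale over $\cT_C$, the derived fiber product gives an obstruction theory for $\cM_L\to\cT_C$. Its tangent complex is the trace-free part $R\!\Hom(F,F)_0[1]$.

We have $\Hom(F,F)_0=0$ by Lemma~\ref{lem:simple}. Expansions are Gorenstein, so Serre duality gives
\[
\Ext^i(F,F)_0^\vee=\Ext^{n-i}(F,F\otimes K_{X/C})_0 .
\]
These groups vanish for $i>n$, which proves that the obstruction theory is perfect when $n=2$. When $n=3$, put $G=\pi_{0*}F$. Lemma~\ref{lem:simple} and the anticanonical section give injections
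\[
\Hom(F,F\otimes K_{X/C})\hookrightarrow\Hom(G,G\otimes K_{X/C})\hookrightarrow\Hom(G,G)=\CC .
\]
A trace-free element maps to a scalar of trace zero. Hence $\Ext^3(F,F)_0=0$, and the obstruction theory is again perfect.

The stack $\cT_C$ is smooth, so virtual pullback of its fundamental class defines $[\cM_L]^{\mathrm{vir}}$, see~\cite{BF,Man}. Virtual pullback of $[\cT_\rho]$ similarly defines $[\cM_{L,\rho}]^{\mathrm{vir}}$. Virtual pullback commutes with Gysin restriction to a point of $C$. At $b\neq0$ the restriction is the usual class $[M_L(X_b)]^{\mathrm{vir}}$, and at $0$ it is $\sum_\rho m_\rho[\cM_{L,\rho}]^{\mathrm{vir}}$. By Theorem~\ref{thm:A} and Lemma~\ref{lem:det}, the stack $\cM_L$ is proper over $C$. The two restrictions therefore have the same degree against $\eta$.
\end{proof}

\end{document}
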